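\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\D}{\mathbf D}
\newcommand{\E}{\mathcal E}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\bI}{b_{\mathrm I}}
\newcommand{\bII}{b_{\mathrm{II}}}
\newcommand{\bIII}{b_{\mathrm{III}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Crack fronts]{Analyticity of non-planar crack fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the front of a $C^{1,\alpha}$ equilibrium crack is real analytic, without assuming that the crack is planar. This holds for the Griffith energy of three dimensional linear elasticity as soon as the crack opens at one point of the front, and for the Mumford--Shah energy in all dimensions.
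\end{abstract}
\maketitle

\section{Introduction}

The edge of a crack in a solid is a {\it thin free boundary}: it has codimension two, and its position is one of the unknowns. In this paper we prove that at equilibrium this edge is real analytic, for cracks which are not confined to a plane.

A {\it crack} in $B_1\subset\R^{n+1}$ is a relatively closed $C^{1,\alpha}$ hypersurface $K$ with boundary. Its boundary $\Gamma$ is the {\it front}. The energy of a displacement $u\in H^1(B_1\setminus K)$ is
\begin{equation}\label{E}
E(u,K):=\int_{B_1\setminus K}W(\nabla u)\,dX+\frac\pi2\,\mathcal H^n(K),\qquad W(A)=\mathbb CA:A.
\end{equation}
We treat the two basic models of variational fracture \cite{FM,AFP}.

\smallskip

(G) {\it The Griffith energy.} Here $n=2$, $u$ takes values in $\R^3$, and
$$W(\nabla u)=2|e|^2+\frac{2\nu}{1-2\nu}(\tr e)^2,\qquad e=\tfrac12(\nabla u+\nabla u^T),$$
with Poisson ratio $0\le\nu<\frac12$. We set $\kappa:=\nu/(1-\nu)\in[0,1)$.

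\smallskip

(MS) {\it The Mumford--Shah energy.} Here $n\ge2$, $u$ is scalar, and $W=|\nabla u|^2$.

\smallskip

Other values of the shear modulus and of the toughness reduce to these after multiplying $u$ by a constant. We say that $(u,K)$ is an {\it equilibrium} if $E$ is stationary under the variations $u+t\varphi$, $\varphi\in H^1(B_1\setminus K)$, and under deformations of $(u,K)$ by smooth vector fields, both with compact support in $B_1$. Minimizers are equilibria. With $\sigma(u):=\mathbb C\nabla u$, the equations away from $\Gamma$ are
\begin{equation}\label{EL}
\begin{cases}
\dv\sigma(u)=0&\text{in $B_1\setminus K$},\\
\sigma(u)\mathbf n=0&\text{on both faces of $K$},\\
\frac\pi2\dv_K\mathbf n=\jump{W(\nabla u)}&\text{on $K$}.
\end{cases}
\end{equation}
Here $\mathbf n$ is the unit normal and $\jump{\cdot}$ is the jump across $K$ in the direction of $\mathbf n$. At distance $d$ from the front we have
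$$\jump u=2b\sqrt d+o(\sqrt d),$$
for a function $b$ on $\Gamma$. In case (G) the components $\bI,\bII,\bIII$ of $b$ along the normal, the inner conormal and the tangent to $\Gamma$ are constant multiples of the stress intensity factors for opening, sliding and tearing. The free boundary conditions on $\Gamma$ are
\begin{equation}\label{front}
\begin{cases}
(1+\kappa)(\bI^2+\bII^2)+\bIII^2=1,\qquad \bI\bII=0&\text{in case (G)},\\
b^2=1&\text{in case (MS)}.
\end{cases}
\end{equation}

The simplest situation is a scalar $u$ which is odd in $x_{n+1}$ and positive for $x_{n+1}>0$, with $K\subset\{x_{n+1}=0\}$. The last equation in \eqref{EL} is then automatic, and the other conditions say that $|u|$ solves the thin one-phase problem of Caffarelli, Roquejoffre and Sire \cite{CRS}. For that problem flat free boundaries are $C^{1,\alpha}$ by \cite{DR} and $C^{2,\alpha}$ by \cite{DS1}, and De Silva and Savin proved in \cite{DS2} that they are $C^\infty$. Barrios, Ros-Oton and Weidner \cite{BRW} extended the last result to general nonlocal operators. In the thin obstacle problem the regular part of the free boundary is analytic \cite{KPS,KRS}. All these results concern one scalar equation and a free boundary which lies in a prescribed hypersurface.

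When $K$ itself is free, higher regularity is known away from the front; for (MS), analyticity there is due to Koch, Leoni and Morini \cite{KLM}. In the plane the front is a point. The behavior of $K$ at this point was studied for (MS) in \cite{BD,AM,DFG}. See also the recent preprints \cite{De,O} on the planar Mumford--Shah conjecture, and \cite{LLN} for planar elasticity. In three dimensions the straight front of (MS) was studied in \cite{L,LM}. We know of no higher regularity result for the front of a non-planar crack. Our main theorems are the following.

\begin{thm}\label{TG}
Let $(u,K)$ be an equilibrium for {\rm(G)}, with $K\in C^{1,\alpha}$ and $\Gamma$ connected. Assume that $\bI\neq0$ at one point of $\Gamma$. Then $\Gamma$ is a real analytic curve, and $\mathbf n$ and $b$ are real analytic along $\Gamma$.
\end{thm}

\begin{thm}\label{TMS}
Let $(u,K)$ be an equilibrium for {\rm(MS)}, with $K\in C^{1,\alpha}$. Then $\Gamma$ is real analytic, and $\mathbf n$ is real analytic along $\Gamma$.
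\end{thm}

No stability, symmetry or smallness of $\bIII/\bI$ is assumed. The proofs use only \eqref{front} and the weak form of \eqref{EL} away from $\Gamma$, so they also give the main theorem of \cite{DS2}. The initial $C^{1,\alpha}$ regularity is a hypothesis; we do not address here the question of when minimizers satisfy it.

For cracks which do not open anywhere we prove slightly less.

\begin{thm}\label{Tclosed}
There is a finite set $\Sigma\subset\R$, depending only on $\nu$ and $\alpha$, such that the front of a $C^{1,\alpha}$ equilibrium for {\rm(G)} is analytic near each of its points, except possibly those where $\bI=0$, $\bII\ne0$ and $|\bIII/\bII|\in\Sigma$.
\end{thm}

We do not know whether $\Sigma$ can be taken empty.

For the classical Bernoulli problem, analyticity follows from the hodograph transform \cite{KNS}. The argument of \cite{DS2} replaces this transform by Schauder estimates for the quotients $u_i/u_n$. Both methods need a derivative of $u$ with a sign, which is not available here. There are two further difficulties.

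The first is that $K$ should not be expected to be smooth up to $\Gamma$. If $\bI\bIII\ne0$, the linearized equations allow the height of $K$ to behave like $d^{1+\beta}$, with an exponent $\beta\in(0,\frac12)$ which depends on $b$ and tends to $0$ with $\bI$ (see \eqref{ind}). For this reason we improve the regularity only in the directions tangent to $\Gamma$.

The second is that the ellipticity of the problem along $\Gamma$ is in question. The front moves both within the tangent plane of $K$ and out of it, and in elasticity these two motions are coupled. Leblond, Karma and Lazarus \cite{LKL} found that the linearization of \eqref{front} has helical solutions of every wavelength at a critical value of $\bIII/\bI$. We show that no such solution, for any value of this ratio, is compatible with the curvature equation in \eqref{EL}. This is the main point of the paper. The proof combines a Wiener--Hopf factorization, an energy identity and a Hardy inequality.

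From this fact we deduce a Schauder estimate at the front by the scaling method of Simon \cite{S}. Analyticity then follows by making translations along $\Gamma$ a parameter of the equation. This idea is due to Angenent \cite{A}, and it was applied to thin free boundaries in \cite{KRS}. We use a version which requires only an a priori estimate, and not the solvability of the linear problem.

Sections 2, 3 and 4 contain the notation and the statements of the linear results, and show how these imply the theorems above. Section 5 is devoted to the Schauder estimate. In Sections 6 and 7 we prove the ellipticity along the front. Two auxiliary results are proved in the Appendix.

\section{Notation and definitions}

\subsection{Notation}
We write $X=(x,x_{n+1})=(x',z)$, with $x'\in\R^{n-1}$ and
$$z=(x_n,x_{n+1})=(r\cos\theta,r\sin\theta),\qquad0\le\theta\le2\pi.$$
The flat crack and its front are
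$$\mathcal P:=\{x_{n+1}=0,\ x_n\ge0\},\qquad L:=\{r=0\},$$
and $\mathcal C_R:=\{|x'|\le R,\ r\le R\}$.

Functions on $\R^{n+1}\setminus\mathcal P$ are viewed as functions of $(x',r,\theta)$. Regularity in $\{r>0\}$ is always meant up to the two faces $\theta=0$ and $\theta=2\pi$. The values on these faces are $f^+$ and $f^-$, so that $\jump f=f^+-f^-$. Functions of $(x',r)$ are identified with functions on $\mathcal P$.

We may decrease $\alpha$, and we assume throughout that $0<\alpha<\frac14$.

\subsection{The class $C_e^\alpha$}
Let $\mathcal B:=\{|x'|\le1,\ \frac12\le r\le1,\ 0\le\theta\le2\pi\}$.

\begin{defn}
A function $P(x',r,\theta)$, defined for $r\ge0$, belongs to $C^\alpha_e$ if its {\it traces} $P(y',0,\cdot)$ belong to $C^\alpha[0,2\pi]$ and
\begin{equation}\label{semi}
[P]_\alpha:=\sup_{y'\in\R^{n-1},\ \lambda>0}\lambda^{-\alpha}\,\big\|P(y'+\lambda x',\lambda r,\theta)-P(y',0,\theta)\big\|_{C^\alpha(\mathcal B)}<\infty.
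\end{equation}
\end{defn}

Two boxes of size $\lambda=|x'-y'|$ centered at $x'$ and $y'$ overlap. Hence the traces at these points differ by at most $C[P]_\alpha\lambda^\alpha$ in $C^\alpha[0,2\pi]$. Considering separately $r\le\lambda$ and $r>\lambda$ we get
\begin{equation}\label{hol}
|P(x',r,\theta)-P(y',r,\theta)|\le C[P]_\alpha|x'-y'|^\alpha.
\end{equation}
If $P$ is supported in $\mathcal C_3$, the choice $\lambda=8$ shows that $[P]_\alpha$ controls the traces. These functions therefore form a Banach algebra, up to a constant factor in the norm. The algebra is preserved by multiplication with smooth functions of $(x',r,\theta)$. It is also preserved by composition with smooth maps, close to the identity, of the form $(x',r,\theta)\mapsto(T(x',r),r,\theta)$.

\section{Solutions in slit domains}

We first recall some classical facts about the flat crack. For each $b$ there is a unique solution $U_b(z)$ of
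\begin{equation}\label{flat}
\dv\sigma(u)=0\quad\text{outside $\mathcal P$},\qquad\sigma(u)^\pm e_{n+1}=0\quad\text{on $\mathcal P$},
\end{equation}
which is homogeneous of degree $\frac12$ and satisfies $\jump{U_b}=2b\sqrt{x_n}$. In case (MS) it is $b\,r^{1/2}\cos\frac\theta2$. In both cases $U_b$ changes sign when $\theta$ increases by $2\pi$, and so do its derivatives.

Any $H^1$ solution of \eqref{flat} in $B_1$ satisfies in $B_{1/2}$
\begin{equation}\label{flatexp}
|\nabla u(X)-\nabla U_{b(x')}(z)|\le Cr^{-1/4}\|\nabla u\|_{L^2},\qquad\|b\|_{C^1}\le C\|\nabla u\|_{L^2},
\end{equation}
for some function $b$; see \cite{CD,CDD}.

The pair $(U_b,\mathcal P)$ is an equilibrium exactly when $b$ satisfies \eqref{front}. Indeed, in case (G) the two components of the $J$-integral around $L$ are, in our units,
$$\tfrac\pi2\big((1+\kappa)(\bI^2+\bII^2)+\bIII^2\big)\qquad\text{and}\qquad\pm\,\pi(1+\kappa)\bI\bII,$$
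see \cite{Ch}. The first must equal the surface tension $\frac\pi2$ and the second must vanish. In case (MS) the two components are $\frac\pi2b^2$ and $0$.

Now let $K$ be a crack with $0\in\Gamma$. After a rotation, near the origin
$$K=\{x_n\ge g_*(x'),\ x_{n+1}=h_*(x)\},$$
where $g_*,h_*\in C^{1,\alpha}$ vanish at $0$ together with their gradients. Let $g(x',r)\in C^{1,\alpha}$ be a harmonic function in a small half ball of $\{(x',r):r>0\}$, with $g(x',0)=g_*(x')$. Subtracting a multiple of $r$ we arrange that $\nabla g(0)=0$. Define
$$h(x',r):=h_*(x',r+g(x',r)),\qquad\psi:=(g,h),\qquad\Phi(x',z):=(x',z+\psi(x',r)).$$
Near the origin $\Phi$ is bi-Lipschitz, it is $C^{1,\alpha}$ away from $L$, and it maps $(\mathcal P,L)$ onto $(K,\Gamma)$. Its tangent map at $(y',0)$ is homogeneous of degree one and will be denoted by $\Phi_{y'}$.

\begin{prop}[Expansion at the front]\label{Pexp}
Let $u\in H^1(B_1\setminus K)$ be a weak solution of the first two equations in \eqref{EL}, and let $w:=u\circ\Phi$. Then $r^{1/2}\nabla w$ coincides near the origin with a function in $C_e^\alpha$. Its trace at $y'$ is $r^{1/2}\nabla(U\circ\Phi_{y'})$, where $U$ is a rotation of one of the functions $U_b$, with crack $\Phi_{y'}(\mathcal P)$.
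\end{prop}

The proof is in the Appendix. The proposition shows that the function $b$ of the Introduction is well defined and H\"older continuous. It also shows that the rescalings $\lambda^{-1/2}u(Z+\lambda X)$, $Z\in\Gamma$, have gradients which converge strongly in $L^2_{loc}$, while the rescaled cracks converge in $C^1$. Stationarity passes to this limit. Thus equilibria satisfy \eqref{front} at all points of $\Gamma$.

\section{The crack problem}

Here we write the problem on a fixed domain, state the two linear theorems, and derive the results of the Introduction from them.

\subsection{Equation in the fixed domain}
For a pair $V=(w,\psi)$ with $\psi=\psi(x',r)$ we set
$$\D V:=(r^{1/2}\nabla w,\ \nabla\psi),$$
where both gradients are taken in $\R^{n+1}$. The dilation
$$V\mapsto(\lambda^{-1/2}w(\lambda X),\lambda^{-1}\psi(\lambda X))$$
changes $\D V$ into $\D V(\lambda X)$. For $V_b:=(U_b,0)$ the function $\D V_b$ depends only on $\theta$.

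Let $d\mathbf m:=dx'\,dr\,d\theta$. A change of variables gives
\begin{equation}\label{lag}
E(u,K)+\int_{\mathcal P}|\nabla g|^2=\int\mathcal F(\theta,\D V)\,d\mathbf m,
\end{equation}
where
$$\mathcal F=W\big(r^{1/2}\nabla w\,(D\Phi)^{-1}\big)\det D\Phi+\frac14\,\mathcal J+\frac1{2\pi}|\nabla g|^2,$$
and $\mathcal J$ is the area element of the map $(x',r)\mapsto(x',r+g,h)$. The function $\mathcal F(\theta,P)$ is analytic for $P$ near $\D V_b(\theta)$. The second term in \eqref{lag} fixes the parametrization of $K$.

Let $(u,K)$ be an equilibrium. Since $g$ is harmonic, both terms in \eqref{lag} are stationary, and
\begin{equation}\label{NL}
\int\mathcal F_P(\theta,\D V)\cdot\D\widetilde V\,d\mathbf m=0,\qquad\quad\mathcal G\big(\D V(x',0,\cdot)\big)=0.
\end{equation}
Here and below $\widetilde V$ is any smooth pair with compact support in $\{r>0\}$.

The second equation in \eqref{NL} is \eqref{front}. Indeed, the normal, conormal and tangent directions at a point of $\Gamma$ are analytic functions of $\nabla\psi(x',0)$. So is $\ell:=\lim_{r\to0} d/r=1+g_r+O(|\nabla\psi|^2)$, and
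\begin{equation}\label{b}
b=\ell^{-1/2}\,\jump{r^{1/2}\p_rw}\quad\text{at $r=0$}.
\end{equation}
Hence $\mathcal G$ is an analytic function of the values of the trace at $\theta=0$ and $\theta=2\pi$.

\subsection{Constant coefficients}
Fix a constant $b$ which satisfies \eqref{front}, and write $U=U_b$. The linearization of \eqref{NL} at $V_b$, with data $F$ and $f$, is
\begin{equation}\label{LIN}
\begin{cases}
\displaystyle\int\mathcal F_{PP}(\theta,\D V_b)\,\D V\cdot\D\widetilde V\,d\mathbf m=\int F\cdot\D\widetilde V\,d\mathbf m,\\[2mm]
\mathcal G'(\D V_b)\,\D V(x',0,\cdot)=f(x').
\end{cases}
\end{equation}
In the linear problem we write $V=(\phi,\psi)$, $\psi=(g,h)$, and we allow complex values.

The variation of $u$ at a fixed point of space is
$$v:=\phi-g\,\p_nU-h\,\p_{n+1}U.$$
We linearize \eqref{EL} on the graph of $h$, using that $\dv\sigma(U)=0$ and $\jump{\p_{n+1}W(\nabla U)}=0$. For $F=0$ the first line of \eqref{LIN} becomes $\Delta g=0$ on $\mathcal P$ together with
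\begin{equation}\label{JAC}
\begin{cases}
\dv\sigma(v)=0&\text{outside $\mathcal P$},\\
\sigma(v)^\pm e_{n+1}=\dv_x\big(h\,\sigma(U)^\pm\big)&\text{on $\mathcal P\setminus L$},\\
\frac\pi4\Delta h=-\jump{\sigma(U):\nabla v}&\text{on $\mathcal P\setminus L$}.
\end{cases}
\end{equation}
Correspondingly, the bilinear form in \eqref{LIN} is twice
\begin{equation}\label{form}
\int\sigma(v):\nabla\widetilde v\,dX+\int_{\mathcal P}\Big(\frac\pi4\nabla h\cdot\nabla\widetilde h+\nabla g\cdot\nabla\widetilde g-h\jump{\sigma(U):\nabla\widetilde v}-\widetilde h\jump{\sigma(U):\nabla v}\Big).
\end{equation}

Away from $L$ the term $\nabla v$ in the equation for $h$ is of lower order. The Schauder estimates for the Laplace equation and for the traction problem, combined with interpolation, give
\begin{equation}\label{loc}
\|V\|_{C^{1,\alpha}(\mathcal B_1)}\le C\big(\|V\|_{L^\infty(\mathcal B_2)}+\|F\|_{C^\alpha(\mathcal B_2)}\big)
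\end{equation}
whenever $\mathcal B_1\Subset\mathcal B_2\Subset\{r>0\}$ are invariant under rotations of $z$. If $F=0$, all higher derivatives are bounded in the same way.

\begin{defn}\label{Dnd}
We say that $b$ is {\it nondegenerate} for the exponent $\alpha$ if:

$(i)$ the system \eqref{JAC} has no nonzero solution $v=r^\mu\varphi(\theta)$, $h=c\,r^{\mu+1/2}$ with $\re\mu=\frac12+\alpha$;

$(ii)$ the problem \eqref{LIN} with zero data has no nonzero solution of the form $V=e^{i\xi'\cdot x'}V(z)$, $|\xi'|=1$, with $\D V\in C_e^\alpha$.
\end{defn}

\begin{thm}[Schauder estimate at the front]\label{TS}
If $b$ is nondegenerate, then every solution of \eqref{LIN} in the whole space with $\D V\in C^\alpha_e$ satisfies
$$[\D V]_\alpha\le C\big([F]_\alpha+[f]_{C^\alpha}\big).$$
\end{thm}

\begin{thm}[Ellipticity along the front]\label{TN}
\

$(a)$ In case {\rm(MS)}, and in case {\rm(G)} when $\bII=0$, $b$ is nondegenerate for all sufficiently small $\alpha$.

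$(b)$ In case {\rm(G)}, for each $\alpha$, all but finitely many $b$ with $\bI=0$ are nondegenerate.
\end{thm}

\subsection{Analyticity}
The next lemma replaces the implicit function theorem. It is proved in the Appendix.

\begin{lem}\label{Lift}
Let $\mathcal X,\mathcal Y$ be Banach spaces, and let $\mathcal N(s,Y)$ be an analytic map from a neighborhood of $0$ in $\R^{n-1}\times\mathcal X$ into $\mathcal Y$. Assume that $\mathcal L:=D_Y\mathcal N(0,0)$ satisfies $\|Y\|\le C\|\mathcal LY\|$. If $\mathcal N(s,Y(s))=0$ and $\|Y(s)\|\le C|s|$ for all small $s$, then $Y(s)$ is analytic near $0$.
\end{lem}

\begin{prop}\label{Pan}
Let $(u,K)$ be an equilibrium, $0\in\Gamma$, and assume that $b(0)$ is nondegenerate. Then $\Gamma$ is analytic near $0$, and so are $\mathbf n$ and $b$ along $\Gamma$.
\end{prop}

\begin{proof}
Write $b=b(0)$, and let $V=(w,\psi)$ be the solution of \eqref{NL} given by $(u,K)$. By Proposition \ref{Pexp}, after a dilation $\D V-\D V_b$ coincides in $\mathcal C_2$ with a function supported in $\mathcal C_3$ whose norm $\delta$ in $C_e^\alpha$ is as small as we wish.

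Let $\eta(x',r)$ be a smooth cutoff, supported in the interior of $\mathcal C_1$ and equal to $1$ near the origin. For small $s\in\R^{n-1}$ set
$$T_s(x',z):=(x'+s\eta,z),\qquad Y(s):=V\circ T_s-V.$$
The map $T_s$ preserves $r$ and $\theta$, so $\D(V\circ T_s)=(\D V\circ T_s)\,DT_s$. It follows that $V\circ T_s$ satisfies \eqref{NL} with $\mathcal F$ and $\mathcal G$ replaced by
$$\mathcal F^s(X,P):=\mathcal F(\theta,P\,DT_s^{-1})\det DT_s,\qquad\mathcal G^s(P):=\mathcal G(P\,DT_s^{-1}).$$
These expressions are analytic in $s$.

Let $\mathcal X$ be the space of pairs $Y$ supported in $\mathcal C_1$ with $\D Y\in C_e^\alpha$, with norm $[\D Y]_\alpha$. Let $\mathcal Y$ be the space of data $(F,f)\in C_e^\alpha\times C^\alpha$ supported in $\mathcal C_1$, modulo the closed subspace of those $(F,0)$ for which $\int F\cdot\D\widetilde V\,d\mathbf m=0$ for all $\widetilde V$. Define
$$\mathcal N(s,Y):=\Big(\mathcal F_P^s(X,\D V+\D Y)-\mathcal F_P(\theta,\D V),\ \ \mathcal G^s(\D V+\D Y)\Big)\in\mathcal Y.$$
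Then $\mathcal N(s,Y(s))=0$.

By the algebra property, $\mathcal N$ is analytic for $|s|+\|Y\|\le c$, with $c$ independent of $\delta$. Moreover $D_Y\mathcal N(s,Y)$ differs from the operator in \eqref{LIN} by at most $C(\delta+|s|+\|Y\|)$. By Theorem \ref{TS}, if $\delta$ and $c$ are small then $D_Y\mathcal N(0,0)$ is bounded below, and
\begin{equation}\label{below}
\|Y\|\le C\|\mathcal N(s,Y)-\mathcal N(s,0)\|\qquad\text{for $|s|+\|Y\|\le c$}.
\end{equation}

Since $V_b\circ T_s=V_b$, we have $Y(s)=(V-V_b)\circ T_s-(V-V_b)$, and so $\|Y(s)\|\le C\delta$. Thus \eqref{below} applies and gives $\|Y(s)\|\le C\|\mathcal N(s,0)\|\le C|s|$. By Lemma \ref{Lift}, $s\mapsto Y(s)\in\mathcal X$ is analytic.

The value at $0$ of the component $\psi$ of $Y$, and the trace of $\D Y$ at $0$, are bounded linear functions of $Y\in\mathcal X$. Hence $\psi(s,0)$ and $\D V(s,0,\cdot)$ are analytic in $s$. Since $\Gamma=\{(s,\psi(s,0))\}$, the conclusion follows from \eqref{b}.
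\end{proof}

Theorems \ref{TMS} and \ref{Tclosed} are immediate from Proposition \ref{Pan} and Theorem \ref{TN}.

To obtain Theorem \ref{TG}, let $O$ be the interior of $\{\bII=0\}$ in $\Gamma$. By \eqref{front}, $O$ contains the point where $\bI\ne0$. If $Z\in\Gamma$ is a limit point of $O$, then $\bII(Z)=0$. By Theorem \ref{TN}$(a)$ and Proposition \ref{Pan}, $\Gamma$ and $\bII$ are analytic near $Z$, and therefore $Z\in O$. Thus $O=\Gamma$, and the proposition applies at every point.

\section{Proof of Theorem \ref{TS}}

We begin with a compactness lemma.

\begin{lem}\label{Lcomp}
Let $V_j$ solve \eqref{LIN}, with $[\D V_j]_\alpha=1$ and $[F_j]_\alpha+[f_j]_{C^\alpha}\to0$. There exist $y'_j$ and $\lambda_j$ such that a subsequence of
\begin{equation}\label{resc}
\lambda_j^{-\alpha}\big(\D V_j(y_j'+\lambda_jx',\lambda_jr,\theta)-\D V_j(y_j',0,\theta)\big)
\end{equation}
converges locally uniformly to $\D V$, where $V$ solves \eqref{LIN} with zero data and $0<[\D V]_\alpha\le1$.
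\end{lem}

\begin{proof}
Choose $y_j',\lambda_j$ for which the quantity in \eqref{semi} is at least $\frac12$. After translating, dilating and multiplying by $\lambda_j^{-\alpha}$, we may take $y_j'=0$ and $\lambda_j=1$.

Up to additive constants, the dilations of $V_j$ at the origin converge to a {\it tangent} $V_j^0$, with $\D V_j^0=\D V_j(0,0,\theta)$. This pair solves \eqref{LIN} with data $F_j(0,0,\theta)$ and $f_j(0)$. After subtracting it we may assume that the traces of $\D V_j$ and $F_j$ vanish at $0$, and that $f_j(0)=0$. Then $F_j\to0$ in $C^\alpha_{loc}(\{r>0\})$, and $f_j\to0$ locally uniformly.

The functions $\D V_j$ are equicontinuous up to $r=0$. A subsequence converges locally uniformly to $\D V$, with $V$ a solution for zero data. By \eqref{loc} applied to $V_j-V$, the convergence holds in $C^\alpha(\mathcal B)$. Hence $[\D V]_\alpha\ge\frac12$.
\end{proof}

The next two lemmas use only condition $(i)$ of Definition \ref{Dnd}.

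\begin{lem}\label{L2D}
Let $V$ solve \eqref{LIN} with zero data. If $\D V\in C_e^\alpha$ does not depend on $x'$, then $[\D V]_\alpha=0$.
\end{lem}

\begin{proof}
After subtracting the tangent we have $|\D V|\le Cr^\alpha$ for all $r>0$. The derivatives $\nabla_{x'}V$ are constant, and this bound forces them to vanish. After subtracting constants,
$$|\phi|\le Cr^{1/2+\alpha},\qquad|\psi|\le Cr^{1+\alpha}.$$
Since $g$ is linear in $r$, it is zero.

The function $r^{-1/2-\alpha}(v,r^{-1/2}h)$ is bounded, together with its derivatives in $(\log r,\theta)$. We take its Fourier transform in $\log r$. Then \eqref{JAC} becomes a family of boundary value problems on $[0,2\pi]$ for the pair $(\varphi,c)$, with a parameter $\mu$ on the line $\re\mu=\frac12+\alpha$. These problems have index zero, and by $(i)$ they are invertible. Their inverses depend smoothly on $\mu$, so the Fourier transform vanishes as a distribution.
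\end{proof}

By the {\it spectrum} of $V$ we mean the support of its Fourier transform in $x'$.

\begin{lem}\label{Lband}
Let $V$ solve \eqref{LIN}, with $\D V\in C_e^\alpha$ and spectrum in $\{\frac12\le|\xi'|\le2\}$. Then
\begin{equation}\label{band}
r^{1/2}|\phi|+|\psi|+|\D V|+|\nabla_{x'}\D V|\le C[\D V]_\alpha,
\end{equation}
\begin{equation}\label{band2}
[\D V]_\alpha\le C\Big([F]_\alpha+[f]_{C^\alpha}+\sup_{1/C\le r\le C}|V|\Big).
\end{equation}
\end{lem}

\begin{proof}
We have $V=\chi*V$ for a fixed Schwartz function $\chi(x')$ whose Fourier transform vanishes near $0$. Thus \eqref{hol} bounds $\D V$ and $\nabla_{x'}\D V$. Also $V$ is the convolution of $\nabla_{x'}V$ with a fixed Schwartz kernel, and \eqref{band} follows.

If \eqref{band2} fails, there is a sequence as in Lemma \ref{Lcomp} with $|V_j|\le1/j$ on $\{1/j\le r\le j\}$. We claim that the $x'$ derivatives of \eqref{resc} tend to zero in the sense of distributions, along a subsequence. If $\lambda_j\to0$, they are $O(\lambda_j^{1-\alpha})$ by \eqref{band}. If $\lambda_j\to\infty$, the functions \eqref{resc} are themselves $O(\lambda_j^{-\alpha})$. In the remaining case the claim follows from $V_j\to0$. So the limit $\D V$ does not depend on $x'$, and this contradicts Lemma \ref{L2D}.
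\end{proof}

We can now prove Theorem \ref{TS}. If it fails, Lemma \ref{Lcomp} provides a solution $V$ with zero data and $0<[\D V]_\alpha<\infty$. By Lemma \ref{L2D} and \eqref{hol}, $\D V$ is not a polynomial in $x'$. Thus the spectrum of $V$ contains a point $\xi'\ne0$, and after a dilation $|\xi'|=1$.

We isolate this frequency, as in Beurling's spectral analysis of bounded functions. There are Schwartz functions $\chi_j(x')$ with spectrum in $B_{1/j}(\xi')$ such that $V_j:=\chi_j*V\ne0$. These are solutions with zero data and $\D V_j\in C_e^\alpha$. By Lemma \ref{Lband} we can normalize $V_j$ so that the supremum in \eqref{band2} equals $1$. After a translation this supremum is almost attained on $\{x'=0\}$.

By \eqref{band} and \eqref{band2}, a subsequence converges to a nonzero solution $V_\infty$ with $\D V_\infty\in C_e^\alpha$. Bernstein's inequality gives
$$|(\nabla_{x'}-i\xi')V_j|\le\frac Cj\sup_{x'}|V_j|.$$
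Hence $V_\infty=e^{i\xi'\cdot x'}V_\infty(z)$, which contradicts $(ii)$. \qed

\section{Reduction to the plane of the crack}

In this section $(v,h)$ is a solution of one of the two types in Definition \ref{Dnd}. For type $(i)$ we set $\xi'=0$. We drop the factor $e^{i\xi'\cdot x'}$ and write $t:=x_n$. Functions of $t>0$ are extended by zero. With $\xi$ dual to $t$, so that $\p_t$ has symbol $i\xi$, let
$$\rho:=|(\xi',\xi)|,\qquad\omega:=(\xi',\xi)/\rho,\qquad a:=t^{-1/2}h.$$
We use the same letter for a symbol and for its Fourier multiplier.

\subsection{Behavior at zero and at infinity}

\begin{lem}\label{Ldec}
For a solution of type $(ii)$, $v$, $h$ and their derivatives decay exponentially as $r\to\infty$. Near $r=0$,
$$g=g_0+g_1t+O(t^{1+\alpha}),\qquad h=h_0+h_1t+O(t^{1+\alpha}),\qquad h''=O(t^{\alpha-1}),$$
$$\phi=\phi_0+r^{1/2}\varphi(\theta)+O(r^{1/2+\alpha}),$$
with $\phi_0$ constant. The expansions of $g$, $h$ and $\phi$ may be differentiated once.
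\end{lem}

\begin{proof}
The expansions restate that $\D V\in C_e^\alpha$. The bound on $h''$ follows from the rescaled higher order version of \eqref{loc}, applied to $V$ minus its tangent.

By \eqref{band}, $v$ and $h$ are bounded for $r\ge1$. Consider the Hermitian form given by \eqref{form} with $g=0$, per unit volume in $x'$, on pairs supported in $\{r>R\}$. By Korn's inequality in the two half spaces, and since $|\xi'|=1$, its first two terms control $\|v\|^2_{H^1}+\|h\|_{H^1}^2$. The coupling terms contain only tangential derivatives of $v$. After an integration by parts along $\mathcal P$ they are bounded by $CR^{-1/2}\|v\|_{H^1}\|h\|_{H^1}$.

We fix $R$ large and test the equation with $\zeta^2(v,h)$, where $\zeta(r)$ vanishes for $r\le R$. This gives
$$\|\zeta v\|_{H^1}+\|\zeta h\|_{H^1}\le C\big(\|\zeta'v\|_{L^2}+\|\zeta'h\|_{L^2}\big).$$
Take $\zeta=\min\{e^{\delta r},je^{-\delta r}\}$ for $r\ge R+1$, with $\delta$ small, and let $j\to\infty$. We obtain exponential decay in $H^1$, and then pointwise by elliptic estimates in unit balls.
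\end{proof}

\subsection{The equations on the half line}
Let
$$\E:=\jump v\otimes e_{n+1}+h\jump{\nabla U}=\big(\jump\phi-t^{-1/2}g\,b\big)\otimes e_{n+1}+a\,b\otimes e_n,$$
and let $Dv$ be the distributional gradient of $v$ in $\R^{n+1}$. We claim that
\begin{equation}\label{dist}
\mathcal S:=\mathbb C\big(Dv-\E\,\delta(x_{n+1})\big)\qquad\text{satisfies}\qquad\dv\mathcal S=0\quad\text{in $\R^{n+1}$}.
\end{equation}
Away from $L$ we have $\mathcal S=\sigma(v)-h\jump{\sigma(U)}\,\delta(x_{n+1})$, and the claim follows from \eqref{JAC}. Thus $\dv\mathcal S$ is a finite sum of derivatives of $\delta(z)$. Its value on a test function $\zeta(z/\lambda)$ is then a polynomial in $1/\lambda$.

For type $(ii)$, each of $v$ and $\E$ is the sum of a term homogeneous of degree $-\frac12$ and a term $O(r^{1/2})$, apart from a constant in $v$. So the same value equals $c\lambda^{-1/2}+O(\lambda^{1/2})$ as $\lambda\to0$. For type $(i)$ it is $O(\lambda^{1/2})$. In both cases the polynomial must vanish, and \eqref{dist} is proved.

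Let $\eta$ be dual to $x_{n+1}$ and let $\mathbf k=(\xi',\xi,\eta)$. Solving \eqref{dist} for $\widehat v$ gives $\widehat{\mathcal S}=-\mathbb Q(\mathbf k)\widehat\E$, where $\mathbb Q$ is the symmetric tensor defined by
$$\mathbb Q(\mathbf k)A:A=\min_cW(A-c\otimes\mathbf k).$$
In case (MS) this minimum is $|A^\perp|^2$, with $A^\perp$ the projection of $A$ on $\mathbf k^\perp$. In case (G) it is $2|A^\perp|^2+2\kappa(\tr A^\perp)^2$, with $A^\perp$ the restriction to $\mathbf k^\perp$ of the symmetric part of $A$.

We invert the transform in $\eta$ and average the two limits $x_{n+1}\to0^\pm$. The part of $\mathbb Q$ which is odd in $\eta$ drops out, and
\begin{equation}\label{mean}
\frac{\sigma(v)^++\sigma(v)^-}2=-\mathcal T\E,\qquad\mathcal T:=\frac1{2\pi}\,\mathrm{p.v.}\!\int_\R\big(\mathbb Q(\mathbf k)-\mathbb Q(e_{n+1})\big)\,d\eta.
\end{equation}
For type $(i)$ this computation holds where $\xi\ne0$. There is no contribution from $\xi=0$, because both sides of \eqref{mean} are homogeneous of non-integer degree.

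Write $\mathcal TA:A=\frac\rho2\mathcal Q(A)$. The form $\mathcal Q$ is computed from
$$\frac1{2\pi}\int\frac{\rho^2}{|\mathbf k|^2}\,d\eta=\frac\rho2,\qquad\frac1{2\pi}\int\frac{\rho^4}{|\mathbf k|^4}\,d\eta=\frac\rho4.$$
In case (MS) we find $\mathcal Q=A_{n+1}^2-(\omega\cdot A)^2$. In case (G), let $A_{ij}$ be the entries of the symmetric part of $A$ in the basis $(\omega,\omega^\perp,e_3)$. If $\mathbf k/|\mathbf k|=c\,\omega+s\,e_3$, then $A^\perp$ has diagonal entries $s^2A_{11}-2scA_{13}+c^2A_{33}$ and $A_{22}$, and off-diagonal entry $cA_{23}-sA_{12}$. Therefore
\begin{equation}\label{Q}
\begin{aligned}
\mathcal Q={}&(1+\kappa)\big(A_{33}^2+2A_{11}A_{33}-3A_{11}^2+4A_{13}^2\big)\\
&+4\kappa(A_{33}-A_{11})A_{22}+4A_{23}^2-4A_{12}^2.
\end{aligned}
\end{equation}

In case (G) we have $b=(\bIII,\bII,\bI)$ in the standard basis. Define
\begin{equation}\label{m}
m:=\jump\phi-t^{-1/2}g\,b+\bI\,a\,e_2,
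\end{equation}
where the last term is omitted in case (MS). In case (G), $\E$ has the same symmetric part as
$$m\otimes e_3+a\,(\bIII e_1+\bII e_2)\otimes e_2.$$
In both cases $\mathcal Q(\E)$ is a quadratic form in $(m,a)$ whose coefficients are functions of $\xi$.

Recall that $\nabla U^-=-\nabla U^+$. The second equation in \eqref{JAC} therefore gives $(\mathcal T\E)e_{n+1}=0$ for $t>0$. Moreover
$$-\jump{\sigma(U):\nabla v}=\jump{\nabla U}:\mathcal T\E=t^{-1/2}(b\otimes e_n):\mathcal T\E.$$
We have obtained the system
\begin{equation}\label{half}
\rho\,\p_m\mathcal Q=0,\qquad\pi\big(h''-|\xi'|^2h\big)=t^{-1/2}\rho\,\p_a\mathcal Q\qquad\text{in $\{t>0\}$}.
\end{equation}
Notice that $m=a=0$ implies $v=0$. Indeed, by \eqref{dist}, $v$ is then an entire solution of $\dv\sigma(v)=0$ which either decays or is homogeneous of non-integer degree.

\subsection{Homogeneous solutions}

\begin{lem}\label{Lind}
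Condition $(i)$ holds for all small $\alpha$. In case {\rm(MS)}, and in case {\rm(G)} with $\bI=0$, it holds for every $\alpha$.
\end{lem}

\begin{proof}
For $\xi'=0$ formula \eqref{Q} reads
$$\mathcal Q=m_1^2+(1+\kappa)\big(m_2^2+(m_3+\bII a)^2\big)-\tau a^2,\qquad\tau:=\bIII^2+4(1+\kappa)\bII^2.$$
In case (MS), $\mathcal Q=m^2-\tau a^2$ with $\tau=1$.

The functions $m$ and $a$ are multiples of $t_+^\mu$, and
$$\rho\,t_+^\mu=\mu\cot(\pi\mu)\,t^{\mu-1}\ne0\qquad\text{for $t>0$}.$$
By \eqref{half}, a nonzero solution has $a\ne0$ and
\begin{equation}\label{ind}
\frac\pi2=\tau\,\frac{\mu\cot\pi\mu}{\frac14-\mu^2}=\frac\tau\pi\sum_{j\ge1}\frac{2j^2}{(j^2-\frac14)(j^2-\mu^2)}.
\end{equation}
The sum is real only if $\mu^2$ is real, that is, only if $\mu=\frac12+\alpha$. If $\tau>0$, the right side increases from $\tau\pi/2$ to $\infty$ on the interval $(\frac12,1)$. So there is at most one root in this interval, and there is none if $\tau\ge1$. Finally $\bI=0$ implies $\tau\ge1$, by \eqref{front}.
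\end{proof}

For $\tau=1$, \eqref{ind} is the equation for the exponents at the planar crack tip studied in \cite{AM,DFG}.

\section{Proof of Theorem \ref{TN}}

It remains to check condition $(ii)$. Let $V$ be a solution of that type, so that $\rho^2=1+\xi^2$. The function $g$ is bounded and $g''=g$, hence $g=g_0e^{-t}$. We will show that $h=0$, $g_0=0$ and $m=0$.

\subsection{Factorization and an energy identity}
We use that
$$\rho=(1-\p_t)^{1/2}(1+\p_t)^{1/2}.$$
The operator $(1+\p_t)^{-1/2}$ is the convolution with $\pi^{-1/2}t_+^{-1/2}e^{-t}$, and $(1-\p_t)^{-1/2}$ is the convolution with the reflected kernel. Set
$$f^\sharp:=\pi^{-1/2}(1+\p_t)^{1/2}f.$$
The values of $f^\sharp$ on $\{t>0\}$ depend only on those of $\rho f$ on $\{t>0\}$:
\begin{equation}\label{anti}
f^\sharp(t)=\frac1\pi\int_t^\infty(y-t)^{-1/2}e^{t-y}(\rho f)(y)\,dy.
\end{equation}

By Lemma \ref{Ldec}, $a$ and the components of $m$ decay exponentially and have expansions
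$$f=f^0t^{-1/2}+f^1t^{1/2}+O(t^{1/2+\alpha}),$$
which can be differentiated once. For such functions
\begin{equation}\label{sharp}
f^\sharp=f^0\delta+f^\flat,\qquad f^\flat(0)=\tfrac12(f^0+f^1),
\end{equation}
where $f^\flat$ vanishes for $t<0$, is continuous on $[0,\infty)$ and decays exponentially. To see this, note that $(t^{-1/2}e^{-t})^\sharp=\delta$, and apply $(1+\p_t)^{-1/2}(1+\p_t)$ to $f-f^0t^{-1/2}e^{-t}$.

We have $a^0=h_0$ and $a^1=h_1$. Denote
$$H:=a^\flat,\quad k:=\int_0^\infty He^{-t}dt,\quad\widetilde h:=h-h_0e^{-t},\quad N:=\int_0^\infty\big(|\widetilde h'|^2+|\widetilde h|^2\big)dt.$$

\begin{lem}\label{Lhardy}
We have $\|H\|_{L^2}^2\le\dfrac4{\pi^2}N$ and $|k|^2\le\dfrac2{\pi^2}N$.
\end{lem}

\begin{proof}
Let $\widetilde a=t^{-1/2}\widetilde h$, so that $\widetilde a^\sharp=H$ and $\pi\|H\|^2_{L^2}=\|\rho^{1/2}\widetilde a\|_{L^2}^2$. This is the least value of $\int(|\nabla\chi|^2+|\chi|^2)$ among the extensions $\chi$ of $\widetilde a$ to the upper half plane. We choose $\chi=\widetilde a(r)(1-\theta/\pi)$ and find
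$$\pi\|H\|_{L^2}^2\le\frac\pi3\int_0^\infty\big(|\widetilde a'|^2+|\widetilde a|^2\big)r\,dr+\frac4\pi\int_0^\infty\frac{|\widetilde a|^2}{4r}\,dr.$$
The sum of the two integrals is $N$, and $\frac\pi3<\frac4\pi$. The bound on $k$ follows from the Cauchy--Schwarz inequality.
\end{proof}

For a function $R$ on $(0,\infty)$ which has a limit at $0$, let
$$\langle R\rangle:=R(0^+)\,\overline{h_0}+\int_0^\infty R\,\overline H\,dt.$$
By \eqref{sharp},
\begin{equation}\label{HH}
2\langle H\rangle=|h_0|^2+h_1\overline{h_0}+2\|H\|^2_{L^2}.
\end{equation}

\begin{lem}\label{Len}
Let $R$ be the restriction of $\frac12(\p_a\mathcal Q)^\sharp$ to $\{t>0\}$. Then
$$N+|h_0|^2+h_1\overline{h_0}+2\langle R\rangle=0.$$
\end{lem}

\begin{proof}
Let $f=\frac12\p_a\mathcal Q$. By \eqref{half}, $\rho f=\frac\pi2t^{1/2}(h''-h)$ for $t>0$. This function is $O(t^{\alpha-1/2})$ and decays exponentially. Since $a$ is the convolution of $t_+^{-1/2}e^{-t}$ with $h_0\delta+H$, formula \eqref{anti} and Fubini's theorem give
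$$\pi\langle R\rangle=\int_0^\infty(\rho f)\,\overline a\,dt=\frac\pi2\int_0^\infty(h''-h)\overline h\,dt.$$
We integrate by parts and use that $\int_0^\infty(|h'|^2+|h|^2)=N+|h_0|^2$.
\end{proof}

Finally, let $\dot b$ denote the variation of $b$ which corresponds to $V$. Linearizing \eqref{b} we obtain
\begin{equation}\label{bdot}
\jump\phi-t^{-1/2}g\,b=-g_0b\,t^{-1/2}+2\dot b\,t^{1/2}+O(t^{1/2+\alpha}).
\end{equation}

\subsection{The case (MS)}
Here $\mathcal Q=m^2-a^2+\rho^{-2}a^2$. The first equation in \eqref{half} gives $m^\flat=0$. By \eqref{sharp} and \eqref{bdot}, $2\dot b=g_0$. The linearized front condition is $\dot b=0$, so $g_0=0$ and $m=0$.

In Lemma \ref{Len} we have $R=-H+\rho^{-2}a^\sharp$. Using \eqref{HH},
$$N-2\|H\|^2_{L^2}+2\|\rho^{-1}a^\sharp\|^2_{L^2(\R)}=0.$$
By Lemma \ref{Lhardy} and $\pi^2>8$ we conclude that $a^\sharp=0$. Hence $h=0$.

\subsection{The case (G) with $\bII=0$}
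After a complex conjugation we may assume that $\xi'=1$. We write
$$p:=\bI,\qquad q:=\bIII,\qquad\gamma:=\frac\kappa{2+\kappa},\qquad S:=\frac\xi{1+\xi^2},$$
so that
\begin{equation}\label{const}
(1+\kappa)p^2+q^2=1,\qquad(1+\kappa)(1-\gamma)=1+\gamma.
\end{equation}
In \eqref{Q} we have $A_{11}=-A_{22}=qSa$ and $4A_{12}^2=q^2(1-4S^2)a^2$. With $m'=(m_1,m_2)$ this gives
\begin{equation}\label{QG}
\begin{aligned}
\mathcal Q={}&|m'|^2+\kappa(\omega\cdot m')^2+(1+\kappa)m_3^2\\
&+2(1-\kappa)qS\,m_3a+q^2\big((1+\kappa)S^2-1\big)a^2.
\end{aligned}
\end{equation}
By \eqref{m} and \eqref{bdot}, the coefficients in the expansion of $m$ are
\begin{equation}\label{m01}
m^0=(-qg_0,\ ph_0,\ -pg_0),\qquad m^1=2\dot b+ph_1e_2.
\end{equation}

\smallskip

{\it Step 1: the shear components.} By \eqref{half} and \eqref{anti},
$$(\mathrm{Id}+\kappa\,\omega\otimes\omega)(m')^\sharp=0\qquad\text{for $t>0$}.$$
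The symbol is positive definite, so there is at most one solution of the form \eqref{sharp} with a given coefficient of $\delta$. It is
$$(m')^\flat=\beta\,(1,i)\,e^{-t},\qquad\beta:=-\gamma\,(m_1^0+im_2^0).$$
Indeed, for this function the Fourier transform of the left side is rational, with at most simple poles at $\xi=\pm i$. The coefficient of $(1+i\xi)^{-1}$ is
$$\Big(\beta+\frac\kappa2(m_1^0+im_2^0+\beta)\Big)(1,i)=0,$$
and the remaining terms are transforms of distributions supported in $\{t\le0\}$. From \eqref{sharp} and \eqref{m01} we get
\begin{equation}\label{shear}
m_1^1=(1+2\gamma)qg_0-2i\gamma\,ph_0,\qquad m_2^1=-(1-2\gamma)ph_0+2i\gamma\,qg_0.
\end{equation}

\smallskip

{\it Step 2: the opening component.} The operator $S$ is the convolution with $\frac i2\operatorname{sgn}(t)e^{-|t|}$. The function $Z:=Sa^\sharp$ therefore satisfies
\begin{equation}\label{Z}
Z(0^+)=\tfrac i2(h_0-k),\qquad Z(t)=-\tfrac i2(h_0+k)e^t\quad\text{for $t<0$}.
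\end{equation}
The equation for $m_3$ in \eqref{half} says that
\begin{equation}\label{open}
(1+\kappa)m_3^\flat=-(1-\kappa)qZ\qquad\text{for $t>0$}.
\end{equation}
Letting $t\to0$ we find
\begin{equation}\label{open1}
(1+\kappa)m_3^1=(1+\kappa)pg_0-i(1-\kappa)q(h_0-k).
\end{equation}

\smallskip

{\it Step 3: the front conditions.} The variations of the tangent $e_1$, the conormal $e_2$ and the normal $e_3$ are, respectively,
$$(0,ig_0,ih_0),\qquad(-ig_0,0,h_1),\qquad(-ih_0,-h_1,0).$$
By \eqref{m01}, the variations of the three intensities are given by
$$2\dot b_{\mathrm I}=m_3^1-2iqh_0,\qquad2\dot b_{\mathrm{II}}=m_2^1+ph_1-2iqg_0,\qquad2\dot b_{\mathrm{III}}=m_1^1+2iph_0.$$
The linearization of \eqref{front} is
$$p\,\dot b_{\mathrm{II}}=0,\qquad(1+\kappa)p\,\dot b_{\mathrm I}+q\,\dot b_{\mathrm{III}}=0.$$
We insert \eqref{shear} and \eqref{open1}, and obtain
\begin{equation}\label{F12}
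p^2h_1=(1-2\gamma)p^2h_0+2i(1-\gamma)pq\,g_0,\qquad\Lambda g_0=ipq\,M,
\end{equation}
where
$$\Lambda:=(1+\kappa)p^2+(1+2\gamma)q^2,\qquad M:=2(1+\gamma)h_0-(1-\kappa)(h_0+k).$$

\smallskip

{\it Step 4: the curvature equation.} By \eqref{QG}, the function $R$ in Lemma \ref{Len} is
$$R=-q^2H+(1-\kappa)q\,Sm_3^\sharp+(1+\kappa)q^2SZ.$$
Since $S$ has a real symbol, $\langle Sf\rangle=\int_\R f\,\overline Z$ for $f\in L^2(\R)$. Also $\langle S\delta\rangle=\frac i2\overline{(h_0+k)}$. Thus \eqref{m01}, \eqref{Z} and \eqref{open} give
$$\langle Sm_3^\sharp\rangle=-\frac i2\,pg_0\overline{(h_0+k)}-\frac{1-\kappa}{1+\kappa}\,q\int_0^\infty|Z|^2,\qquad\langle SZ\rangle=\frac18|h_0+k|^2+\int_0^\infty|Z|^2.$$
Define
\begin{align*}
I&:=(1+\kappa)N+2(1+\gamma)|h_0|^2,\\
J&:=N-2\|H\|_{L^2}^2+\frac{1+\kappa}4|h_0+k|^2+\frac{8\kappa}{1+\kappa}\int_0^\infty|Z|^2.
\end{align*}
With \eqref{HH} and \eqref{const}, the identity of Lemma \ref{Len} becomes
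$$(1+\kappa)p^2\big(N+|h_0|^2+h_1\overline{h_0}\big)+q^2J-i(1-\kappa)pq\,g_0\overline{(h_0+k)}=0.$$
We eliminate $h_1$ by the first equation in \eqref{F12}, and get $p^2I+q^2J+ipq\,g_0\overline M=0$. The second equation in \eqref{F12} then yields
\begin{equation}\label{key}
\Lambda\,(p^2I+q^2J)=p^2q^2|M|^2.
\end{equation}

\smallskip

{\it Step 5: conclusion.} Suppose that $h\ne0$. Then $I>0$. By Lemma \ref{Lhardy} and $\kappa\ge0$,
$$J\ge\Big(1-\frac8{\pi^2}\Big)N+\frac{1+\kappa}4|h_0+k|^2>0,$$
since $N=0$ implies $k=0$. Hence \eqref{key} forces $pq\ne0$. The Cauchy--Schwarz inequality applied to the left side of \eqref{key} now gives
\begin{equation}\label{lower}
|M|\ge\sqrt{(1+\kappa)J}+\sqrt{(1+2\gamma)I}\ge\frac{1+\kappa}2|h_0+k|+\sqrt{(1+2\gamma)I}.
\end{equation}

On the other hand,
$$M=\frac{1+\kappa}2(h_0+k)+M',\qquad M':=\Big(\frac{1+\kappa}2+2\gamma\Big)h_0-\frac{3-\kappa}2\,k.$$
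Since $0\le\kappa<1$, Lemma \ref{Lhardy} gives
$$|M'|^2\le\Big((1+2\gamma)|h_0|+\frac3{\sqrt2\,\pi}\sqrt N\Big)^2\le\Big(\frac{(1+2\gamma)^2}{2+2\gamma}+\frac9{2\pi^2}\Big)I<(1+2\gamma)I.$$
In the last step we used
$$\frac9{2\pi^2}<\frac12\le\frac{1+2\gamma}{2+2\gamma}=(1+2\gamma)-\frac{(1+2\gamma)^2}{2+2\gamma}.$$
This contradicts \eqref{lower}. Thus $h=0$. Then $g_0=0$ by \eqref{F12}, and $m=0$ by Steps 1 and 2.

We have proved $(ii)$ for every $\alpha$. Together with Lemma \ref{Lind} this gives part $(a)$.

\begin{rem}
Steps 1--3 rederive, in the form needed here, the first order formulas for the stress intensity factors of Rice \cite{R}, Gao and Rice \cite{GR}, and Movchan, Gao and Willis \cite{MGW}. Suppose that we ignore the curvature equation and formally take $h$ constant in $t$. Then $h_1=0$ and $h_0+k=\sqrt2\,h_0$. For $p\ne0$ the system \eqref{F12} then has a nonzero solution exactly when
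$$\frac{(1-\nu)^2q^2}{p^2}=\frac{(1-\nu)(2-3\nu)}{3(2-\nu)-4\sqrt2\,(1-2\nu)}.$$
The left side is the square of the ratio of the tearing and opening stress intensity factors, and this is the critical value of \cite{LKL}. So the front conditions alone are not elliptic, and Step 4 cannot be omitted.
\end{rem}

\subsection{The case (G) with $\bI=0$}
The admissible vectors form the closed curve
$$b(\vartheta)=\big(\cos\vartheta,\ (1+\kappa)^{-1/2}\sin\vartheta,\ 0\big).$$
All of them satisfy $(i)$, by Lemma \ref{Lind}.

Let $\mathcal X_1$ be the Banach space of pairs $V=e^{ix_1}V(z)$ with norm $[\D V]_\alpha$. Let $\mathcal Y_1$ be the space of data $(F,f)$ with the same dependence on $x_1$, modulo the subspace used in Proposition \ref{Pan}. The coefficients of \eqref{LIN} are polynomials in $b$. They define a family of bounded operators $\mathcal L_\vartheta:\mathcal X_1\to\mathcal Y_1$ which is holomorphic in the complex variable $\vartheta$.

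The last term in \eqref{band2} is a compact seminorm on $\mathcal X_1$. Hence $\mathcal L_\vartheta$ has closed range and finite dimensional kernel for real $\vartheta$. This property is stable under small perturbations, so it holds in a connected complex neighborhood of $\R$.

For a holomorphic family of operators with closed range and finite dimensional kernel, the dimension of the kernel is constant outside a discrete set, and it is larger on that set \cite{Ma}. By Section 7.3 with $p=0$, $\mathcal L_0$ is injective. Thus $\mathcal L_\vartheta$ is injective for all but finitely many $\vartheta\in[0,2\pi]$. This proves part $(b)$. \qed

\section{Appendix}

\noindent{\it Proof of Proposition $\ref{Pexp}$.}
After a dilation $|\nabla\psi|$ is small. The function $w$ is a weak solution of a system $\dv(\mathbb A\nabla w)=0$ outside $\mathcal P$, with the natural boundary condition on $\mathcal P$. The coefficients $\mathbb A$ are smooth functions of $D\Phi$ and are uniformly close to $\mathbb C$.

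Fix a point $Y=(y',0)$ near the origin, and let $\mathbb A_0(\theta)$ be the coefficients given by $\Phi_{y'}$. Then
$$|\mathbb A-\mathbb A_0|\le C|X-Y|^\alpha.$$
The solutions for $\mathbb A_0$ are the functions $u_0\circ\Phi_{y'}(X-Y)$, where $u_0$ is a rotation of a solution of \eqref{flat}. Let $w_b$ be the one which comes from $U_b$. By \eqref{flatexp}, for each solution $w_0$ in $B_\lambda(Y)$ there is a $b$ such that
\begin{equation}\label{dec}
|b|^2\le C\lambda^{-n}\int_{B_\lambda}|\nabla w_0|^2,\qquad\int_{B_{\delta\lambda}}|\nabla(w_0-w_b)|^2\le C\delta^{n+\frac12}\int_{B_\lambda}|\nabla w_0|^2,
\end{equation}
for all small $\delta$. All balls here are centered at $Y$.

Let $\lambda_j=\lambda_0\delta^j$ and $b_0=0$. Given $b_j$, set
$$\varepsilon_j^2:=\lambda_j^{-n}\int_{B_{\lambda_j}}|\nabla(w-w_{b_j})|^2.$$
Let $w_0$ be the solution for $\mathbb A_0$ which equals $w$ on $\p B_{\lambda_j}$. Korn's inequality in the two half balls gives
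$$\|\nabla(w-w_0)\|_{L^2(B_{\lambda_j})}\le C\lambda_j^\alpha\|\nabla w\|_{L^2(B_{\lambda_j})}.$$
We apply \eqref{dec} to $w_0-w_{b_j}$ and find $b_{j+1}$ with
$$\varepsilon_{j+1}\le C\delta^{1/4}\varepsilon_j+C_\delta\lambda_j^\alpha(\varepsilon_j+|b_j|),\qquad|b_{j+1}-b_j|\le C\big(\varepsilon_j+\lambda_j^\alpha|b_j|\big).$$
Since $\alpha<\frac14$, we can fix $\delta$ with $C\delta^{1/4}\le\frac12\delta^\alpha$. Then $|b_j|+2C\varepsilon_j$ increases at each step at most by a factor $1+C'\lambda_j^\alpha$, so it stays bounded. It follows that $\varepsilon_j\le C\lambda_j^\alpha$, that $b_j$ converges to some $b$, and that
$$\int_{B_\lambda}|\nabla(w-w_b)|^2\le C\lambda^{n+2\alpha}.$$

The difference $w-w_b$ solves the system with coefficients $\mathbb A$ and right hand side $\dv((\mathbb A_0-\mathbb A)\nabla w_b)$. We rescale the box of size $\lambda$ at $Y$ to $\mathcal B$. On a neighborhood of $\mathcal B$ the rescaled $\mathbb A-\mathbb A_0$ has $C^\alpha$ norm at most $C\lambda^\alpha$. By the Schauder estimates, the rescaled $r^{1/2}\nabla(w-w_b)$ has norm at most $C\lambda^\alpha$ in $C^\alpha(\mathcal B)$. The constants are uniform in $y'$, and we conclude by multiplying with a cutoff function. \qed

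\medskip

\noindent{\it Proof of Lemma $\ref{Lift}$.}
We write the equation as $\mathcal LY=\mathcal R(s,Y)$, where $\mathcal R$ and $D_Y\mathcal R$ vanish at the origin.

First we show that $Y$ has a Taylor expansion of every order at $0$. Assume that $Y(s)=P(s)+O(|s|^j)$ for a polynomial $P$ of degree less than $j$. This holds for $j=1$ with $P=0$. Then
$$\mathcal L(Y-P)(s)=\mathcal R(s,P(s))-\mathcal LP(s)+O(|s|^{j+1}).$$
The analytic function $\mathcal R(s,P)-\mathcal LP$ is therefore $O(|s|^j)$. Its homogeneous part of degree $j$ is
$$y(s)=\lim_{\lambda\to0}\lambda^{-j}\mathcal L(Y-P)(\lambda s).$$
The range of $\mathcal L$ is closed, so it contains all the values of $y$, and hence its coefficients. Thus $Y=P+\mathcal L^{-1}y+O(|s|^{j+1})$.

We obtain a formal solution $\sum Y_\beta s^\beta$. Let $\mathcal R^*(s,\zeta)$ be the scalar power series whose coefficients are the norms of the multilinear Taylor coefficients of $\mathcal R$. It converges near $0$, and it has no constant term and no term linear in $\zeta$ alone. The equation $\zeta=C\mathcal R^*(s,\zeta)$ therefore has an analytic solution $\sum\zeta_\beta s^\beta$ which vanishes at $0$. By induction on $|\beta|$, $\|Y_\beta\|\le\zeta_\beta$.

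So the formal series converges to a solution $\widetilde Y(s)$. Finally,
$$\|Y-\widetilde Y\|\le C\|\mathcal R(s,Y)-\mathcal R(s,\widetilde Y)\|\le C|s|\,\|Y-\widetilde Y\|,$$
and $Y=\widetilde Y$ for small $s$. \qed

\end{document}
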